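\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\allowdisplaybreaks
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\epsilon}

\title[Classification of dynamics on graph algebras]{Classification of dynamics on the $C^*$-algebras of reducible graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

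\begin{abstract}
We consider the dynamics on the $C^*$-algebra and the Toeplitz algebra of a finite graph obtained by giving each edge a positive weight. We suppose that the weights of the closed paths in each nontrivial strongly connected component generate a dense subgroup of the real line, and classify these dynamics up to cocycle conjugacy. For graphs without sources, the filtered $K$-theory of the graph algebra and the critical inverse temperatures of the components form a complete invariant. For graphs with sources, and for Toeplitz algebras, there is exactly one more invariant. It is a cohomology class built from the leading coefficients of the partition functions at the phase transitions, and it can be nonzero only when the graph is reducible.
\end{abstract}

\maketitle

\section{Introduction}

A positive function $F$ on the edges of a finite graph $E$ gives a dynamics $\alpha_t(s_e)=e^{itF(e)}s_e$ on the graph algebra $C^*(E)$ and on the Toeplitz algebra $\T C^*(E)$. The equilibrium states of these systems are now well understood. For $F=1$, Enomoto, Fujii and Watatani treated the simple Cuntz-Krieger algebras \cite{EFW}, and an Huef, Laca, Raeburn and Sims found all the KMS states for reducible graphs \cite{aHLRS}. General weights were studied by Exel and Laca \cite{EL}, and Christensen and Thomsen extended the analysis of \cite{aHLRS} to them \cite{CT}. These calculations attach an inverse temperature $\beta_C$ to each nontrivial strongly connected component $C$ and a partition function to each vertex, and they show how the positions of the components govern the phase transitions.

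It is natural to ask how much of the dynamics these data remember. The structure of the KMS states is unchanged by bounded perturbations of the Hamiltonian, so the most one can hope for is a classification up to cocycle conjugacy. For $F=1$ and primitive vertex matrices, Bratteli and Kishimoto showed that the stabilised dynamics is determined by the shift-equivalence class of the matrix \cite{BK}. For dynamics which are not periodic, the main results concern flows with the Rokhlin property \cite{K1,K2,Sz1}, and these have no KMS states. Kishimoto asked whether the quasi-free flows on $\Oo_2$ with rationally independent weights of the same sign are classified by their inverse temperature, and Neagu proved that this is so for generic weights (see \cite{N} and its introduction). We know of no corresponding result for non-simple graph algebras or for Toeplitz algebras, which is where phase transitions occur.

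Here we answer the question for all finite graphs and all weights which are \emph{non-lattice}, in the sense that the weights of the closed paths in each nontrivial component generate a dense subgroup of $\RR$. If no component is a single cycle, this excludes only a countable union of hyperplanes. Our main theorem (Theorem~\ref{main}) says that two such dynamics are cocycle conjugate if and only if there is an isomorphism of the underlying algebras which matches two pieces of equilibrium data. The first is the function $C\mapsto\beta_C$. The second we call the \emph{amplitude class}. The partition function of a source has a pole at $\beta_C$ for certain components $C$; the leading coefficients at these poles give a function on the edges of a finite bipartite graph, and the amplitude class is its class in the first cohomology of that graph. Since isomorphisms are governed by filtered $K$-theory \cite{ERRS}, we obtain a classification by $K$-theory and finitely many real numbers.

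For graphs without sources the amplitude class is absent (Corollary~\ref{nosources}), and the case of one vertex and two loops settles Kishimoto's question. For Toeplitz algebras it gives new moduli. In Example~\ref{holonomy} we find a continuum of inequivalent dynamics on one Toeplitz algebra whose KMS simplices have the same dimension at every inverse temperature, and which all become cocycle conjugate on the graph algebra. When the $\beta_C$ are distinct, every cohomology class occurs (Proposition~\ref{range}).

We state the theorem and prove that the data are invariant in \S\ref{sec:main}. For the converse we work directly with the generators, and do not use crossed products. In \S\ref{sec:tables}--\ref{sec:exist} we count paths by weight and use the result to build homomorphisms which are almost equivariant. In \S\ref{sec:unique} we prove a uniqueness theorem for these homomorphisms. The plan is that of R{\o}rdam \cite{R}, but the usual Rokhlin towers in the core \cite{BKRS} are not almost invariant under our dynamics. The main step is to remove the short periodic orbits of the shift by a small and almost invariant perturbation, after which we can use towers of clopen sets. We complete the proof in \S\ref{sec:intertwine}, and close with examples and some remarks on the range of the invariant and on our hypotheses.

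\section{Background}

\subsection{Graph algebras and their dynamics}\label{ss:graphs}
Throughout, $E$ is a finite directed graph with at least one edge, and $A$ is its vertex matrix. We follow the conventions of \cite{CBMS,aHLRS}. Thus $vE^*w$ is the set of paths with range $v$ and source $w$, a vertex $v$ is a \emph{source} if $vE^1=\emptyset$, and $p_v=\sum_{e\in vE^1}s_es_e^*$ in $C^*(E)$ when $v$ is not a source. We write $L(E)$ for the dense $*$-subalgebra spanned by the $s_\mu s_\nu^*$, and call the linear combinations of the $s_\mu s_\mu^*$ \emph{diagonal}. The diagonal elements are the locally constant functions on the space $X$ of infinite paths and finite paths whose source is a source of $E$; the projection $s_\mu s_\mu^*$ corresponds to the cylinder set $Z(\mu)$.

A \emph{potential} is a function $F:E^1\to(0,\infty)$. We extend it additively to paths and write $F_{\min}$ for its least value on $E^1$. The associated dynamics $\alpha$ fixes each $p_v$ and satisfies $\alpha_t(s_e)=e^{itF(e)}s_e$. We denote its generator by $\delta$. Two systems $(B,\alpha)$ and $(B',\alpha')$ are \emph{cocycle conjugate} if there are an isomorphism $\theta:B\to B'$ and a continuous unitary $\alpha'$-cocycle $(u_t)$ such that $\theta\circ\alpha_t=\Ad u_t\circ\alpha'_t\circ\theta$. For self-adjoint $h$, the derivation $\delta_h:=\delta+i[h,\cdot]$ generates a cocycle perturbation of $\alpha$. For a unitary $U\in L(E)$ we put
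\[
U\cdot h:=UhU^*-iU\delta(U^*),\quad\text{so that}\quad \delta_{U\cdot h}\circ\Ad U=\Ad U\circ\delta_h.
\]
This is an isometric affine action of the unitary group of $L(E)$.

Toeplitz algebras are included in this setting. Form $\tilde E$ from $E$ by adding a source $\tilde v$ for each vertex $v$ which is not a source, and for each $e\in E^1v$ an edge $\tilde e$ from $\tilde v$ to $r(e)$ with $F(\tilde e)=F(e)$. Then $s_e\mapsto s_e+s_{\tilde e}$ gives an equivariant isomorphism of $\T C^*(E)$ onto $C^*(\tilde E)$ \cite[Theorem~3.7]{MT}, and the sources of $\tilde E$ correspond to the vertices of $E$.

\subsection{Components and ideals}
We write $v\leq w$ when $vE^*w\neq\emptyset$, and use the same symbol for the induced order on strongly connected components. A component is \emph{nontrivial} if it contains a cycle. We say that $F$ is \emph{non-lattice} if, for every nontrivial component $C$, the numbers $F(\mu)$ for closed paths $\mu$ in $C$ generate a dense subgroup of $\RR$. \emph{We assume this from now on.} Then no component is a single cycle, so $E$ satisfies Condition~(K).

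Let $\Pp(E)$ be the partially ordered set of nontrivial components and sources. For $C\in\Pp(E)$, let $I_C$ be the ideal generated by $\{p_v:v\in C\}$. By \cite[Theorem~4.9]{CBMS}, the ideals of $C^*(E)$ correspond to the saturated hereditary subsets of $E^0$, and hence to the upward closed subsets of $\Pp(E)$. So the $I_C$ are the nonzero ideals which are not sums of smaller ones, and the ideal generated by $p_v$ contains $I_C$ if and only if $v\leq C$. The ideal $I_C$ is an algebra of compact operators exactly when $C$ is a source. Thus an isomorphism $\theta:C^*(E)\to C^*(E')$ induces an order isomorphism $C\mapsto C'$ of $\Pp(E)$ onto $\Pp(E')$, determined by $\theta(I_C)=I_{C'}$, which takes sources to sources.

\subsection{Partition functions}\label{ss:partition}
Put $A(\beta)(v,w)=\sum_{e\in vE^1w}e^{-\beta F(e)}$. For components $C,D$ we write $A_{C,D}(\beta)$ for the corresponding block, $A_C(\beta):=A_{C,C}(\beta)$, and $R_C(\beta):=(1-A_C(\beta))^{-1}$. For nontrivial $C$ there is a unique $\beta_C>0$ such that $A_C(\beta_C)$ has spectral radius $1$, and we write $x^C$ for its Perron-Frobenius eigenvector with $\|x^C\|_1=1$. The function $R_C$ has a simple pole at $\beta_C$, and the residue is a strictly positive matrix with range spanned by $x^C$. It has no other pole in $\operatorname{Re}\beta\geq\beta_C$: if $1$ is an eigenvalue of $A_C(\beta_C+it)$, then Wielandt's theorem implies that $tF(\mu)\in2\pi\ZZ$ for all closed paths $\mu$ in $C$, so $t=0$.

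Grouping paths according to the chain $D_0<\dots<D_n$ of components which they visit gives
\begin{equation}\label{green}
G_\beta(v,w):=\sum_{\mu\in vE^*w}e^{-\beta F(\mu)}=\sum\big(R_{D_0}A_{D_0,D_1}R_{D_1}\cdots R_{D_n}\big)(\beta)(v,w).
\end{equation}
When $F=1$, $\sum_vG_\beta(v,w)$ is the partition function $y_w$ of \cite{aHLRS}.

For a nontrivial component $C$ and a vertex $w\geq C$, we say that $(C,w)$ is \emph{dominant} if $\beta_D\leq\beta_C$ for all nontrivial $D$ with $C\leq D\leq w$. We then write $k(C,w)$ for the greatest number of components in a chain of such $D$ which all have $\beta_D=\beta_C$. Each term of \eqref{green} with $v\in C$ begins with $R_C$, so there is a number $\kappa(C,w)>0$ such that
\begin{equation}\label{kappa}
\lim_{\beta\downarrow\beta_C}(\beta-\beta_C)^{k(C,w)}G_\beta(v,w)=\kappa(C,w)x^C_v\quad\text{for }v\in C.
\end{equation}
We call $\kappa(C,w)$ the \emph{amplitude} of the pair. If $v\geq C$ and $v\notin C$, then the limit in \eqref{kappa} is $0$.

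\subsection{KMS states}\label{ss:KMS}
A \emph{KMS$_\beta$ functional} on a unital algebra is a positive multiple of a KMS$_\beta$ state. We use the following facts. If $\omega$ is such a functional, then $\{x:\omega(x^*x)=0\}$ is a two-sided ideal; and if $\beta_n\to\beta$, then a weak* limit of KMS$_{\beta_n}$ states is a KMS$_\beta$ state \cite[\S5.3]{BR}. If $p$ is a full invariant projection in $B$, then restriction is a bijection between the KMS$_\beta$ functionals on $B$ and those on $pBp$ (\cite[Theorem~3.2]{LN}, \cite[Theorem~2.4]{T}). The algebra $C^*(E_C)$ of a nontrivial component has a KMS$_\beta$ state if and only if $\beta=\beta_C$, and that state is unique \cite{EL,CT}.

\section{The classification theorem}\label{sec:main}

\begin{thm}\label{main}
Suppose that $E$ and $E'$ are finite graphs with non-lattice potentials $F$ and $F'$, and let $\alpha$ and $\alpha'$ be the associated dynamics. Then $(C^*(E),\alpha)$ and $(C^*(E'),\alpha')$ are cocycle conjugate if and only if there is an isomorphism $\theta:C^*(E)\to C^*(E')$ such that
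\begin{enumerate}
\item[(a)] $\beta_{C'}=\beta_C$ for every nontrivial component $C$, and
\item[(b)] there are real numbers $a_C$ and $b_z$ such that
\[
\ln\kappa(C',z')-\ln\kappa(C,z)=a_C+\beta_Cb_z
\]
for every dominant pair $(C,z)$ in which $z$ is a source.
\end{enumerate}
Given such a $\theta$, there are a self-adjoint $h\in C^*(E')$ and an isomorphism $\Phi$, homotopic to $\Ad U\circ\theta$ for some unitary $U$, which carries $\alpha$ to the dynamics generated by $\delta_h$.
\end{thm}

Let $\Dd(E,F)$ be the bipartite graph whose vertices are the nontrivial components and the sources, with an edge for each dominant pair $(C,z)$. The \emph{amplitude class} is the class in $H^1(\Dd(E,F);\RR)$ of the cochain
\[
(C,z)\mapsto\beta_C^{-1}\ln\kappa(C,z).
\]
Condition (a) implies that $\theta$ identifies $\Dd(E,F)$ with $\Dd(E',F')$, and (b) says that it preserves the amplitude class.

Both conditions involve only the map $\Pp(E)\to\Pp(E')$, that is, the induced homeomorphism of primitive ideal spaces. By \cite{ERRS}, a homeomorphism is induced by an isomorphism if and only if it is covered by an isomorphism of ordered reduced filtered $K$-theory which preserves the class of the unit. So $\theta$ can be replaced by $K$-theoretic data. In particular, we have the following.

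\begin{cor}\label{nosources}
For finite graphs without sources and non-lattice potentials, a complete invariant for the cocycle conjugacy class of $(C^*(E),\alpha)$ consists of the ordered reduced filtered $K$-theory of $C^*(E)$, the class of the unit, and the function $C\mapsto\beta_C$ on the primitive ideal space.
\end{cor}

The passage from $E$ to $\tilde E$ in \S\ref{ss:graphs} does not change the nontrivial components, and $\kappa(C,\tilde v)=\kappa(C,v)$. Thus the theorem also gives:

\begin{cor}\label{toeplitz}
For non-lattice potentials, $(\T C^*(E),\alpha)$ and $(\T C^*(E'),\alpha')$ are cocycle conjugate if and only if there is an isomorphism of the Toeplitz algebras for which the induced bijections $C\mapsto C'$ of nontrivial components and $z\mapsto z'$ of vertices satisfy \textnormal{(a)}, and satisfy \textnormal{(b)} for all dominant pairs $(C,z)$ with $z\in E^0$.
\end{cor}

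We prove the necessity of (a) and (b) now, using Connes' $2\times2$ matrix trick. The converse occupies the next five sections.

\begin{proof}[Proof of necessity in Theorem~\ref{main}]
Suppose that $\theta\circ\alpha_t=\Ad u_t\circ\alpha_t'\circ\theta$. Give $B:=M_2(C^*(E'))$ the dynamics $\Ad\operatorname{diag}(u_t,1)\circ\alpha'_t$, and identify its diagonal corners with $(C^*(E),\alpha)$ and $(C^*(E'),\alpha')$. Fix a nontrivial component $C$, and put $p=\sum_{v\in C}p_v$ in the first corner and $q=\sum_{v\in C'}p_v$ in the second. Both are full invariant projections in $B_C:=(p+q)B(p+q)$. This algebra has a unique maximal ideal $J$, which is generated by the $s_es_e^*$ with $r(e)\in C$ and $s(e)\notin C$, and the two corners of $B_C/J$ are $C^*(E_C)$ and $C^*(E'_{C'})$. So \S\ref{ss:KMS} implies that $\beta_C=\beta_{C'}$, which is (a). It also implies that there is a unique KMS$_{\beta_C}$ functional $\omega$ on $B_C$ which vanishes on $J$ and has $\omega(p)=1$. We put $a_C:=\ln\omega(q)$.

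Next let $z$ be a source of $E$. Then $p_z$ is an invariant minimal projection, so $Bp_z$ is a Hilbert space, and the dynamics restricts to a unitary group $e^{itH}$ on it which implements the dynamics on $B$. The space $p_{z'}Bp_z$ is spanned by a unit vector $y$, and $Hy=b_zy$ for some $b_z\in\RR$. The vectors $s_\mu$ for $\mu\in E^*z$ and $s_\nu y$ for $\nu\in E'^*z'$ form an orthonormal basis of eigenvectors, with eigenvalues $F(\mu)$ and $F'(\nu)+b_z$.

Suppose that $(C,z)$ is dominant. By (a), so is $(C',z')$, and $k(C',z')=k(C,z)$. For $\beta>\beta_C$, the formula $\omega_\beta(x)=\operatorname{Tr}(e^{-\beta H}x)$ defines a KMS$_\beta$ functional on $B_C$, and \eqref{kappa} gives
\[
\lim_{\beta\downarrow\beta_C}\frac{\omega_\beta(q)}{\omega_\beta(p)}=e^{-\beta_Cb_z}\frac{\kappa(C',z')}{\kappa(C,z)}.
\]
So the functionals $\omega_\beta/\omega_\beta(p)$ have a weak* limit point, which is a KMS$_{\beta_C}$ functional. For $r(e)\in C$ and $s(e)\notin C$, we have $\omega_\beta(s_es_e^*)=e^{-\beta F(e)}G_\beta(s(e),z)=o(\omega_\beta(p))$. Thus the limit point vanishes on $J$, and must be $\omega$. Evaluating it at $q$ gives (b).
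\end{proof}

\section{Configurations and tables}\label{sec:tables}

A \emph{configuration} is a finite nonempty set $P$ in which each element $j$ has a \emph{site} $s(j)\in E^0$ and an \emph{energy} $F(j)\in\RR$. We view a vertex $v$ as a one-point configuration with energy $0$, and write $P[t]$ for $P$ with all energies increased by $t$. The \emph{nodes} of $P$ are the formal products $\xi=j\mu$ with $\mu\in s(j)E^*$; such a node has site $s(\mu)$ and energy $F(j)+F(\mu)$. They form a forest $P^*$ in which the children of $\xi$ are the nodes $\xi e$. For $S\subset P^*$, we write $Sw$ for the set of nodes in $S$ with site $w$, and if $S$ is finite we put $[S]=(|Sw|)_w\in\ZZ^{E^0}$.

A \emph{cut} is a finite set $N$ of nodes which contains the ancestors of its members, and in which no site is a source. Its \emph{leaves} are the elements of $\partial N:=(P\cup NE^1)\backslash N$. They form a configuration, and
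\begin{equation}\label{leaves}
[\partial N]=[P]+(A^t-1)[N].
\end{equation}

Let $p_P$ be the diagonal matrix with entries $p_{s(j)}$. A \emph{unitary $x:P\to Q$} is a $Q\times P$ matrix over $C^*(E)$ with $x^*x=p_P$ and $xx^*=p_Q$. We extend $\delta$ to $Q\times P$ matrices by $\delta(x)_{kj}=\delta(x_{kj})+i(F(k)-F(j))x_{kj}$. For $\xi=j\mu$, let $s_\xi$ be the column with $s_\mu$ in position $j$, so that $\delta(s_\zeta s_\xi^*)=i(F(\zeta)-F(\xi))s_\zeta s_\xi^*$. Given cuts $N$ of $P$ and $N'$ of $Q$ and a site-preserving bijection $f:\partial N\to\partial N'$, we get a unitary
\[
g=\sum_{\xi\in\partial N}s_{f(\xi)}s_\xi^*:P\to Q.
\]
As in the theory of topological full groups \cite{M}, we call $g$ a \emph{table}. Its \emph{width} is $\|\delta(g)\|=\max|F(f(\xi))-F(\xi)|$. The Cuntz-Krieger relation allows us to enlarge $N$ and $N'$ together without changing $g$, so products of tables are tables. By \cite[Lemma~4.3 and Theorem~7.1]{AMP}, every nonzero projection in $C^*(E)$ is equivalent to some $p_P$, and $p_P$ is equivalent to $p_Q$ only if there is a table from $P$ to $Q$.

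Suppose that $q\ne0$ is a diagonal projection and $h$ is diagonal and self-adjoint. Write $q=\sum s_\mu s_\mu^*$, where $h$ takes a constant value $h_\mu$ on each $Z(\mu)$. These paths, with energies $F(\mu)+h_\mu$, form a configuration which we denote by $(q,h)$. It is well defined up to tables of width $0$, and the row $(s_\mu)$ identifies the matrices over it with $qC^*(E)q$ and the derivation $\delta$ with $\delta_h$. In this way the nonzero finite sums of elements $s_\mu s_\nu^*$ with orthogonal range projections and orthogonal initial projections become tables, and we use the word for them too.

The kernel of the quotient map $\T C^*(E)\to C^*(E)$ is the direct sum of the algebras $\mathcal K(\ell^2(E^*v))$ over the vertices $v$ which are not sources. So a unitary $x:P\to Q$ lifts to Fredholm operators $\ell^2(P^*v)\to\ell^2(Q^*v)$. Their indices form a vector $\ind x\in\ZZ^{E^0}$, which we take to be $0$ at the sources. The index is additive and homotopy invariant, and for a table we have $\ind g=[N]-[N']$.

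Since $K_0(\T C^*(E))=\ZZ^{E^0}$ and $K_1(\T C^*(E))=0$ \cite[\S8]{Ka}, the six-term sequence shows that $\ind$ embeds $K_1(C^*(E))$ in $\ker(A^t-1)$. Every unitary $x:P\to Q$ is the product of a table and a unitary from $P$ to $P$, so \eqref{leaves} gives
\begin{equation}\label{indexeq}
[Q]-[P]=(A^t-1)\ind x.
\end{equation}
Condition (K) implies that $C^*(E)$ has real rank zero \cite{HS}. Hence the $K_1$-group of every corner embeds in $K_1(C^*(E))$, and a unitary in a corner with trivial $K_1$-class is connected to the identity \cite{Lin}. Thus
\begin{equation}\label{K1inj}
\text{a unitary $x:P\to P$ is connected to $p_P$ if and only if $\ind x=0$.}
\end{equation}

For tables we need a quantitative version of \eqref{K1inj}. The factorisation in the second half of the proof is familiar from the theory of quantum walks \cite{GNVW}.

\begin{lem}\label{homotopy}
Suppose that $g:P\to P$ is a table with $\ind g=0$ and width at most $\eps$, where $0<2\eps\leq F_{\min}$. Then there is a path $(g_t)_{t\in[0,1]}$ of unitaries with entries in $L(E)$ from $p_P$ to $g$ such that $\|g_t-g_{t'}\|\leq4\pi|t-t'|$ and $\|\delta(g_t)\|\leq24\eps$.
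\end{lem}

\begin{proof}
Call a node regular if its site is not a source. For large $\tau$ we can present $g$ with $N$ the set of regular nodes of energy at most $\tau$. Then $N'$ contains all regular nodes of energy at most $\tau-\eps$, and none of energy greater than $\tau+\eps$. So the nodes in $N\backslash N'$ and $N'\backslash N$ have energies in $(\tau-\eps,\tau+\eps]$, and are leaves of $N\cap N'$. Since $[N]=[N']$, there is a site-preserving involution of $\partial(N\cap N')$ which exchanges $N\backslash N'$ with $N'\backslash N$ and fixes the other leaves. The corresponding table $g'$ has width at most $2\eps$, and can also be presented using the cuts $N$ and $N'$. Thus $g=g'(g'^*g)$ is a product of two tables of width at most $3\eps$, each given by a permutation of the leaves of a single cut.

Let $f$ be one of these permutations. For each $c\in6\eps\ZZ$ and each site, the number of leaves which $f$ moves from energy less than $c$ to energy at least $c$ equals the number which it moves the other way. Let $f_1$ be an involution which exchanges these two sets for every $c$ and every site, and fixes the other leaves. Then $f_1$ preserves the energy intervals $[c-3\eps,c+3\eps)$, and $ff_1$ preserves the intervals $[c,c+6\eps)$. So $g$ is a product of four unitaries, each lying in a finite-dimensional algebra spanned by matrix units $s_\zeta s_\xi^*$ for leaves with the same site and energies in the same interval of length $6\eps$. On such an algebra $\delta$ has norm at most $6\eps$. We get $g_t$ by replacing each factor with its $t$-th power, defined using the principal logarithm.
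\end{proof}

\section{Counting paths}\label{sec:count}

For a configuration $P$, let $n_{P,w}(t)$ be the number of nodes in $P^*w$ with energy at most $t$. We write $P\leq C$ if $s(j)\leq C$ for some $j\in P$. For nontrivial $C$ we define
\[
m_C(P):=\sum_\xi e^{-\beta_CF(\xi)}x^C_{s(\xi)}\in[0,\infty],
\]
where the sum is over the nodes which have site in $C$ and have no ancestor with site in $C$. The vector $(m_C(v))_v$ is the analogue of the eigenvector $(z^C,x^C,0)$ in \cite[Theorem~4.3]{aHLRS}, except that we allow infinite entries. We have $m_C(P)>0$ if and only if $P\leq C$, and $m_C(P)<\infty$ if and only if $\beta_D<\beta_C$ for all nontrivial $D$ with $P\leq D<C$. Since $A_C(\beta_C)x^C=x^C$, we have $m_C(\partial N)=m_C(P)$ for every cut $N$.

The next lemma is a renewal theorem for reducible graphs (compare \cite{La}).

\begin{lem}\label{renewal}
Suppose that $P^*w$ is infinite. Let $\beta_0$ be the maximum of $\beta_C$ over the nontrivial $C$ with $P\leq C\leq w$, let $k$ be the greatest number of components in a chain of such $C$ with $\beta_C=\beta_0$, and let $\Cc$ be the set of least elements of these longest chains. Then $0<m_C(P)<\infty$ for $C\in\Cc$, and
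\[
n_{P,w}(t)\sim\frac{t^{k-1}e^{\beta_0t}}{\beta_0(k-1)!}\sum_{C\in\Cc}m_C(P)\kappa(C,w)\quad\text{as }t\to\infty.
\]
\end{lem}

\begin{proof}
For $C\in\Cc$, the pair $(C,w)$ is dominant with $k(C,w)=k$, and no nontrivial $D$ with $P\leq D<C$ has $\beta_D\geq\beta_0$. So $m_C(P)$ is finite and positive. By \S\ref{ss:partition}, the series $\sum_{\xi\in P^*w}e^{-\beta F(\xi)}$ converges for $\operatorname{Re}\beta>\beta_0$ and extends meromorphically, and its only pole in $\operatorname{Re}\beta\geq\beta_0$ is one of order $k$ at $\beta_0$. A term of \eqref{green} contributes to the leading coefficient only if its chain meets $\Cc$, and it can do so only once. Splitting paths where they enter $C\in\Cc$ and using \eqref{kappa}, we find that this coefficient is $c=\sum_{C\in\Cc}m_C(P)\kappa(C,w)$. Delange's Tauberian theorem \cite{D} says that the counting function of a Dirichlet series with nonnegative coefficients and these analytic properties is asymptotic to $ct^{k-1}e^{\beta_0t}/(\beta_0(k-1)!)$.
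\end{proof}

We define $d(P,Q)\in[0,\infty]$ to be the infimum of the $\eps>0$ such that
\begin{gather*}
e^{-\beta_C\eps}m_C(P)\leq m_C(Q)\leq e^{\beta_C\eps}m_C(P),\\
n_{P,z}(t-\eps)\leq n_{Q,z}(t)\leq n_{P,z}(t+\eps)
\end{gather*}
for all nontrivial components $C$, all sources $z$ and all $t$. Then $d$ is a pseudometric, $d(\partial N,P)=0$ for every cut $N$, and
\begin{equation}\label{dsum}
d\big(\textstyle\bigsqcup_jP_j[t_j],\bigsqcup_jQ_j[t_j]\big)\leq\max_jd(P_j,Q_j).
\end{equation}
If there is a table of width $\eps$ from $P$ to $Q$, then $d(P,Q)\leq\eps$. The main result of this section is a converse.

\begin{prop}\label{matching}
Suppose that $x:P\to Q$ is a unitary, that $d(P,Q)<\eps$, and that $2\eps\leq F_{\min}$. Then there is a table $g:P\to Q$ of width at most $3\eps$ with $\ind g=\ind x$.
\end{prop}

\begin{proof}
Since $d(P,Q)<\infty$, the same nontrivial components lie above $P$ and $Q$. So $P^*w$ and $Q^*w$ are infinite for the same set $W$ of vertices $w$, and Lemma~\ref{renewal} applies to both with the same $\beta_0$, $k$ and $\Cc$. It follows that there is $t_0$ such that
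\begin{equation}\label{slack}
\begin{aligned}
n_{P,w}(t+\eps)&\geq n_{Q,w}(t)+\|\ind x\|_\infty,\\
n_{Q,w}(t+\eps)&\geq n_{P,w}(t)+\|\ind x\|_\infty
\end{aligned}
\end{equation}
for $w\in W$ and $t\geq t_0$. We take $t_0$ greater than the energies of the elements of $P$ and $Q$ and of all nodes with sites outside $W$, and fix $\tau\geq t_0+2\eps+\max F$.

Let $N$ be the set of regular nodes of $P$ with energy at most $\tau$. For each vertex $v$ which is not a source, list $Q^*v$ in order of energy, and let $N'v$ consist of the first $|Nv|-(\ind x)_v$ nodes. If $v\notin W$, then $(\ind x)_v=|P^*v|-|Q^*v|$ because both spaces are finite-dimensional, so $N'v=Q^*v$. With \eqref{slack}, this shows that $N'$ contains all regular nodes of energy at most $\tau-\eps$, and none of energy greater than $\tau+\eps$. Since $2\eps\leq F_{\min}$, $N'$ is a cut. We have $[N]-[N']=\ind x$, and so $[\partial N]=[\partial N']$ by \eqref{leaves} and \eqref{indexeq}. Let $g$ be the table which matches $(\partial N)w$ with $(\partial N')w$ in order of energy, for every $w$.

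It remains to estimate the width. For a finite set $S$ of nodes, let $S_w(t)$ be the number of nodes in $Sw$ with energy greater than $t$. We claim that
\begin{equation}\label{tails}
(\partial N)_w(t+\eps)\leq(\partial N')_w(t)\quad\text{whenever }|t-\tau|\geq\eps.
\end{equation}
By \eqref{slack}, we have $N_v(t+\eps)\leq N'_v(t)$ for all $v$ and all $t\geq t_0$. For $t\geq\tau+\eps$, we have $(\partial N)_w(t)=\sum_{e\in E^1w}N_{r(e)}(t-F(e))$, and similarly for $N'$, so \eqref{tails} holds. Now suppose that $t\leq\tau-\eps$. If $w$ is not a source, then the right side of \eqref{tails} counts all of $(\partial N')w$. If $w$ is a source, then every node with site $w$ and energy at most $\tau$ is a leaf, so \eqref{tails} follows from $n_{Q,w}(t)\leq n_{P,w}(t+\eps)$. This proves the claim.

For $|t-\tau|<\eps$ we apply \eqref{tails} at $\tau+\eps$, and deduce that $(\partial N)_w(t+3\eps)\leq(\partial N')_w(t)$ for all $t$. The same argument works with $N$ and $N'$ interchanged. Thus $g$ has width at most $3\eps$.
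\end{proof}

\section{Almost equivariant homomorphisms}\label{sec:exist}

We now fix an isomorphism $\theta$ and constants $a_C$, $b_z$ as in Theorem~\ref{main}. For a configuration $P$ over $E'$ and $C,z\in\Pp(E)$, we put
\[
m_C(P):=e^{a_C}m_{C'}(P)\quad\text{and}\quad n_{P,z}(t):=n_{P,z'}(t-b_z).
\]
With these conventions $d$ extends to a pseudometric on the configurations over both graphs, and \eqref{dsum} still holds. Replacing $\theta$, $a_C$, $b_z$ by $\theta^{-1}$, $-a_C$, $-b_z$ gives the same pseudometric.

An \emph{$\eps$-map} from one of our two graph algebras to either of them is a pair $(\phi,h)$, where $\phi$ is a unital homomorphism which takes the generators $p_v$ and $s_e$ to tables, $h$ is a self-adjoint diagonal element of the codomain, and
\[
\|\delta_h\phi(s_e)-iF(e)\phi(s_e)\|\leq\eps\quad\text{and}\quad d\big((\phi(p_v),h),v\big)\leq\eps
\]
for all $e$ and $v$. Such a $\phi$ takes tables to tables and diagonal elements to diagonal elements. By the Leibniz rule, for each $a\in L(E)$ there is a constant $K_a$, independent of $(\phi,h)$, such that
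\begin{equation}\label{leibniz}
\|\delta_h\phi(a)-\phi(\delta(a))\|\leq K_a\eps.
\end{equation}

\begin{lem}\label{compose}
Suppose that $(\phi,h)$ is an $\eps$-map. If $\eps'$ is small enough, then $(\psi\circ\phi,h'+\psi(h))$ is a $2\eps$-map for every $\eps'$-map $(\psi,h')$ defined on the codomain of $\phi$.
\end{lem}

\begin{proof}
The first estimate follows from \eqref{leibniz} for $\psi$ with $a=\phi(s_e)$. For the second, write $\phi(p_v)=\sum s_\mu s_\mu^*$ with $h$ constant on each $Z(\mu)$. Then $\psi(s_\mu)$ is a table of width at most $|\mu|\eps'$ from $(\psi(p_{s(\mu)}),h')$, shifted by the weight of $\mu$, to $(\psi(s_\mu s_\mu^*),h')$. So by \eqref{dsum}, the distance between $(\psi(\phi(p_v)),h'+\psi(h))$ and $(\phi(p_v),h)$ is at most $(1+\max|\mu|)\eps'$.
\end{proof}

For unital homomorphisms, we write $\phi\simeq\psi$ if $\Ad U\circ\phi$ is homotopic to $\psi$ for some unitary $U$. This equivalence relation is compatible with composition. Since paths of projections are implemented by paths of unitaries, we can always choose $U$ so that the homotopy is constant on the $p_v$. If $\phi(p_v)=\psi(p_v)$ for all $v$, then $\phi(s_e)=u_{r(e)}\psi(s_e)$ for the unitaries
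\begin{equation}\label{uv}
u_v=\sum_{e\in vE^1}\phi(s_e)\psi(s_e)^*
\end{equation}
in the corners determined by the $\psi(p_v)$. If these all have index $0$, then $\phi\simeq\psi$ by \eqref{K1inj}.

\begin{prop}\label{existence}
For every $\eps>0$ there is an $\eps$-map $(\phi,h)$ from $C^*(E)$ to $C^*(E')$ with $\phi\simeq\theta$.
\end{prop}

\begin{lem}\label{copy}
For $v\in E^0$ and $\eps>0$, there is a configuration $P$ over $E'$ such that $p_P$ is equivalent to $\theta(p_v)$ and $d(P,v)\leq\eps$.
\end{lem}

\begin{proof}
Choose $P$ with $p_P$ equivalent to $\theta(p_v)$. We are free to change the energies, and to replace $P$ by the leaves of a cut. We have $P\leq C'$ if and only if $v\leq C$. Let $\Cc_v:=\{C:0<m_C(v)<\infty\}$. By (a), $m_C(P)$ is finite for $C\in\Cc_v$, and $m_C(P)=m_C(v)\in\{0,\infty\}$ for all other $C$, whatever the energies are.

We first arrange that $m_C(P)=m_C(v)$ for $C\in\Cc_v$. Replace $P$ by the leaves of the cut consisting of the regular nodes $j\mu$ with $|\mu|<n$, and let $P_C$ be the set of leaves with site in $C'$. Since $C'$ is not a single cycle, $|P_C|\to\infty$ as $n\to\infty$. Give the leaves in $P_C$ a common energy $t_C$, and give the leaves outside $\bigcup_{C\in\Cc_v}P_C$ energies so large that they contribute at most $1/n$ to $m_C(P)$ for each $C\in\Cc_v$. Then
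\[
m_C(P)=e^{a_C-\beta_Ct_C}\sum_{j\in P_C}x^{C'}_{s(j)}+\sum_{D\in\Cc_v,\,D<C}O\big(|P_D|e^{-\beta_Ct_D}\big)+o(1).
\]
We choose the $t_C$ by induction along the order. Suppose that $|P_D|e^{-\beta_Dt_D}$ is bounded in $n$ for each $D<C$ in $\Cc_v$. Then $t_D\to\infty$, and since $\beta_D<\beta_C$, the error terms tend to $0$. So for large $n$ we can solve $m_C(P)=m_C(v)$ for $t_C$, and then $|P_C|e^{-\beta_Ct_C}$ is bounded. We fix one large $n$.

Now let $z$ be a source. The numbers $|vE^*z|$ and $|P^*z'|$ are the ranks of $p_v$ and $p_P$ in corresponding irreducible representations, so they are equal. If they are infinite, then for each component $C$ appearing in Lemma~\ref{renewal}, condition (b) gives
\[
m_{C'}(P)\kappa(C',z')=e^{\beta_Cb_z}m_C(v)\kappa(C,z).
\]
So that lemma implies that $n_{P,z'}(t-b_z)\sim n_{v,z}(t)$. List $P^*z'$ and $vE^*z$ in order of energy as $(\xi_l)$ and $(\mu_l)$. Since the counting functions grow exponentially, $F'(\xi_l)+b_z-F(\mu_l)\to0$. So in either case there are only finitely many $z$ and $l$ with $|F'(\xi_l)+b_z-F(\mu_l)|>\eps$. Pass to a cut which has all these $\xi_l$ among its leaves, and change their energies to $F(\mu_l)-b_z$. Nodes at sources have no children and do not contribute to any $m_C$, so nothing else changes, and now $d(P,v)\leq\eps$.
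\end{proof}

\begin{proof}[Proof of Proposition~\ref{existence}]
We may suppose that $\eps\leq F'_{\min}$. By Lemma~\ref{copy} there are configurations $P_v$ with $d(P_v,v)\leq\eps/7$, and columns $y_v$ with $y_v^*y_v=\theta(p_v)$ and $y_vy_v^*=p_{P_v}$. For $v$ not a source, put $P_v^+:=\bigsqcup_{e\in vE^1}P_{s(e)}[F(e)]$. The leaves of the cut $\{v\}$ of $v$ form the configuration $\bigsqcup_{e\in vE^1}s(e)[F(e)]$, so \eqref{dsum} gives $d(P_v^+,P_v)<\eps/3$. The row $x_v=(y_v\theta(s_e)y_{s(e)}^*)_{e\in vE^1}$ is a unitary from $P_v^+$ to $P_v$. By Proposition~\ref{matching}, there is a table $g_v:P_v^+\to P_v$ with the same index and width at most $\eps$. Let $g_e$ be the restriction of $g_{r(e)}$ to the summand indexed by $e$. Then $\{p_{P_v},g_e\}$ is a Cuntz-Krieger $E$-family in the matrices over $P:=\bigsqcup_vP_v$, and $\|\delta(g_e)-iF(e)g_e\|\leq\eps$.

Since $p_P$ is equivalent to $1$, there is a table $g=\sum s_{f(\xi)}s_\xi^*$ from $P$ to $(1,0)$. Put
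\[
\phi(p_v)=gp_{P_v}g^*,\quad\phi(s_e)=gg_eg^*,\quad h=\sum_\xi\big(F'(\xi)-F'(f(\xi))\big)s_{f(\xi)}s_{f(\xi)}^*.
\]
As a table from $P$ to $(1,h)$, $g$ has width $0$, so $(\phi,h)$ is an $\eps$-map. The unitary $U=g(y_v)_v$ satisfies $U\theta(p_v)U^*=\phi(p_v)$, and the unitaries \eqref{uv} for $\Ad U\circ\theta$ and $\phi$ are the $gx_vg_v^*g^*$, which have index $0$. Thus $\phi\simeq\theta$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{thm}\label{uniqueness}
Suppose that $\Ff\subset C^*(E)$ is finite and $\eta>0$. Then there is $\eps>0$ such that, for every $\eps$-map $(\phi,h)$ from $C^*(E)$ to itself with $\phi\simeq\id$, there is a unitary $U\in L(E)$ satisfying
\[
\|U\phi(a)U^*-a\|<\eta\ \text{ for }a\in\Ff,\quad\text{and}\quad\|U\cdot h\|<\eta.
\]
\end{thm}

The idea is to spread the difference between $\phi$ and the identity along tall towers for the shift on $X$. Periodic points prevent us from finding towers of clopen sets, so we begin by perturbing the shift. Suppose that $g\in C^*(E)$ is a unitary table which commutes with the $p_v$. Then $\{p_v,gs_e\}$ is a Cuntz-Krieger family, and the $gs_e$ act on $X$ as the inverse branches of a local homeomorphism $T_g:X\backslash X_0\to X$, where $X_0$ is the set of sources. For $g=1$ we get the shift.

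\begin{prop}\label{aperiodic}
For $M\in\NN$ and $\eta,\eta'>0$, there are a unitary table $g$ and a unitary $W\in L(E)$, both commuting with the $p_v$, such that $\|\delta(g)\|\leq\eta'$, $\|\delta(W)\|\leq\eta'$,
\[
\|W^*s_eW-gs_e\|\leq\eta\quad\text{for }e\in E^1,
\]
and $T_g$ has no periodic points of period at most $M$.
\end{prop}

For the proof we need a version of Berg's technique \cite{B}, which says that a line can absorb a fixed point. We identify permutations of $\Omega:=\ZZ\cup\{\infty\}$ with unitaries on $\ell^2(\Omega)$, and write $\sigma$ for the permutation which fixes $\infty$ and sends $k$ to $k+1$.

\begin{lem}\label{berg}
For $M\in\NN$ and $\eta>0$, there are a permutation $\sigma'$ of $\Omega$ with no cycles of length at most $M$ and a unitary $V$, such that $V-1$ and $\sigma'-\sigma$ have finitely many nonzero entries and $\|V^*\sigma V-\sigma'\|\leq\eta$.
\end{lem}

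\begin{proof}
Let $m>M$ be large, let $f_k$ be the transposition of $k$ and $k+m$, and put $V_1=\prod_{k=1}^{m-1}f_k^{(m-k)/(m-1)}$. Since $\sigma f_k\sigma^{-1}=f_{k+1}$, we have
\[
V_1^*\sigma V_1\sigma^{-1}=f_1\prod_{k=2}^mf_k^{1/(m-1)},
\]
and hence $\|V_1^*\sigma V_1-f_1\sigma\|\leq\pi/(m-1)$. The permutation $f_1\sigma$ has the cycle $(1\,2\,\cdots\,m)$, the fixed point $\infty$, and one infinite orbit. Let $\sigma'$ agree with $f_1\sigma$ on the infinite orbit and permute the other $m+1$ points cyclically. On the span of these points, $f_1\sigma$ and $\sigma'$ have eigenvalues $e^{2\pi ik/m}$ and $e^{2\pi ik/(m+1)}$ for $0\leq k\leq m$. So there is a unitary $V_2$ on this span with $\|V_2^*f_1\sigma V_2-\sigma'\|\leq2\pi/(m+1)$. Take $V=V_1V_2$.
\end{proof}

We apply the lemma to a long repetition of a short closed path $\mu$, which plays the part of the fixed point. The line consists of the paths obtained by replacing one stretch of the repetition with another closed path of almost the same weight.

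\begin{proof}[Proof of Proposition~\ref{aperiodic}]
Take $\sigma'$ and $V$ from Lemma~\ref{berg} with tolerance $\eta/2$, and choose $n\geq M$ with $\pi M/n\leq\eta/2$. Define unitaries $z_j$ and permutations $c_j$ by
\begin{gather*}
z_{-1}=1,\qquad z_j=\sigma^{j-n}V^{j/n}\sigma'^{\,n-j}\ \ (0\leq j\leq n),\qquad z_j=V\ \ (j\geq n),\\
c_0=z_0^*=\sigma'^{\,-n}\sigma^n,\qquad c_j=\sigma'\sigma^{-1}\ \ (j\geq1).
\end{gather*}
For $1\leq j\leq n$ we have $z_j^*\sigma z_{j-1}=\sigma'^{\,j-n}V^{-1/n}\sigma'^{\,n-j+1}$, and hence
\begin{equation}\label{zc}
\|z_j^*\sigma z_{j-1}\sigma^{-1}-c_j\|\leq\eta/2\quad\text{for all }j\geq0.
\end{equation}

Let $\mathcal M$ be a set of closed paths of length at most $M$ which are not proper powers, with one path from each class under cyclic permutation. For $\mu\in\mathcal M$, let $\Gamma_\mu$ be the set of $\gamma\in E^*r(\mu)$ with $|\gamma|\leq n$ which do not have the form $\gamma'\mu$. The infinite paths $\gamma\mu^\infty$ for $\mu\in\mathcal M$ and $\gamma\in\Gamma_\mu$ are distinct. Choose $k_0\geq1$ so large that their initial segments of length $k_0$ are distinct. After conjugating $\sigma'$ and $V$ by a power of $\sigma$, we may suppose that all the matrices $z_j-1$, $\sigma z_j\sigma^{-1}-1$ and $c_j-1$ are supported in $I\times I$ for a finite set $I=\{\infty\}\cup\{k_0,\dots,k_1\}$.

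\emph{Step 1: the construction for one closed path.} Fix $\mu\in\mathcal M$ and put $v=r(\mu)$. By Condition (K), there is a closed path at $v$ which neither extends $\mu$ nor is extended by it. By Dirichlet's approximation theorem, it has a power $\nu$ such that $|F(\nu)-aF(\mu)|\leq\eta'/2$ for some integer $a\geq1$. Put $S=s_\mu$ and $\ell=k_1+M+a$, and define
\[
R_\infty=S^\ell,\qquad R_k=S^ks_\nu S^{\ell-k-a}\quad(0\leq k\leq k_1+M).
\]
These are isometries in $p_vC^*(E)p_v$ with orthogonal ranges, and $SR_k=R_{\sigma(k)}S$ whenever both sides are defined. Suppose that $y=(y_j)_{j\geq0}$ is a sequence of $I\times I$ matrices which is constant for $j\geq J$. With $q_j=S^jS^{*j}$ and $q_0=p_v$, we put
\[
\langle y\rangle:=1+\sum_{k,l\in I}R_k\Big(\sum_{j<J}(y_j-1)_{kl}(q_j-q_{j+1})+(y_J-1)_{kl}\,q_J\Big)R_l^*.
\]
This does not depend on $J$. The map $y\mapsto\langle y\rangle$ preserves products and adjoints, does not increase distances, and takes sequences of permutations to tables. Each $\langle y\rangle-1$ is supported under $q_{k_0}$. On these elements $\delta$ is implemented by $(F(\nu)-aF(\mu))\sum_{k\in I\backslash\{\infty\}}R_kR_k^*$, so $\|\delta\langle y\rangle\|\leq\eta'$ when the $y_j$ are unitary. Since $SR_k=R_{\sigma(k)}S$, we have
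\[
1+S(\langle z\rangle-1)S^*=\big\langle(\sigma z_{j-1}\sigma^{-1})_j\big\rangle.
\]
So by \eqref{zc}, the table $g_\mu:=\langle c\rangle$ satisfies
\begin{equation}\label{loop}
\big\|\langle z\rangle^*\big(1+S(\langle z\rangle-1)S^*\big)-g_\mu\big\|\leq\eta/2.
\end{equation}

\emph{Step 2: the unitaries $g$ and $W$.} We write $\langle\cdot\rangle_\mu$ to show the dependence on $\mu$, and put
\[
g=\prod_{\mu\in\mathcal M}g_\mu,\qquad W=1+\sum_{\mu\in\mathcal M}\sum_{\gamma\in\Gamma_\mu}s_\gamma\big(\langle z^{1-|\gamma|/n}\rangle_\mu-1\big)s_\gamma^*.
\]
The terms in the sum are supported on the disjoint sets $Z(\gamma\mu^{k_0})$. Thus $g$ and $W$ are unitaries which commute with the $p_v$, and $\delta(g)$ and $\delta(W)$ have norm at most $\eta'$. We have $s_eW=W's_e$ for $W':=1+\sum_es_e(W-1)s_e^*$. The paths $e\gamma$ with $\gamma\in\Gamma_\mu$ and $|\gamma|<n$ are the paths of positive length in $\Gamma_\mu$, together with $\mu$ itself. So on $Z(\gamma\mu^{k_0})$ with $|\gamma|>0$, the unitary $W^*W'$ is a copy of $\langle z^{1/n}\rangle_\mu$, and is within $\pi/n$ of $1$. On $Z(\mu^{k_0})$ it is
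\[
\langle z\rangle_\mu^*\big(1+s_\mu(\langle z^{1-(|\mu|-1)/n}\rangle_\mu-1)s_\mu^*\big),
\]
which by \eqref{loop} is within $\eta/2+\pi M/n$ of $g_\mu$. Elsewhere it is $1$. Thus $\|W^*W'-g\|\leq\eta$, and $\|W^*s_eW-gs_e\|\leq\eta$.

\emph{Step 3: periodic points.} Suppose that $T_g$ has a periodic orbit of period at most $M$. Write $t_e=gs_e$. Then the orbit contains a point $x$ with $t_\mu^mx=x$ for some $\mu\in\mathcal M$ and $1\leq m\leq M$. Since $g$ does not change the first $k_0$ edges of any path, the point $t_\gamma t_\mu^jx$ has the same first $k_0$ edges as $\gamma\mu^\infty$, for every final segment $\gamma$ of $\mu$ and every $j$. By the choice of $k_0$, this point lies outside the support of $g$ when $0<|\gamma|<|\mu|$, and outside the supports of the other $g_{\mu'}$ when $\gamma=\mu$. So $t_\mu$ acts on the points $t_\mu^jx$ as $g_\mu S$, in the notation of Step~1.

The union of the ranges of the $R_k$ for $k\in I$ contains $\mu^\infty$, and $g_\mu$ is the identity outside it. Since $\mu^\infty$ is the only periodic point of $S$, some $t_\mu^jx$ lies in the range of some $R_k$ with $k\in I$. Now $g_\mu SR_l=g_\mu R_{\sigma(l)}S=R_{\sigma'(l)}S$ whenever $R_{\sigma(l)}$ is defined, so our choice of $\ell$ gives $(g_\mu S)^mR_k=R_{\sigma'^m(k)}S^m$. The ranges of the $R_l$ are disjoint, so $\sigma'^m(k)=k$, which contradicts the choice of $\sigma'$.
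\end{proof}

We also need a one-sided version of Krieger's marker lemma \cite{Kr}.

\begin{lem}\label{marker}
Suppose that $T=T_g$ has no periodic points of period at most $M$. Then there is a clopen set $Y\subset X\backslash X_0$ such that $Y,T^{-1}Y,\dots,T^{-M}Y$ are disjoint, and such that every point reaches $Y\cup X_0$ in a bounded number of steps.
\end{lem}

\begin{proof}
Call a clopen set $Y$ separated if $Y\cap T^{-j}Y=\emptyset$ for $1\leq j\leq M$. We can cover $X$ by separated sets $O_1,\dots,O_r$. Put $Y_0=\emptyset$ and
\[
Y_l=T^{-M}Y_{l-1}\cup\Big(O_l\,\Big\backslash\bigcup_{j=0}^{2M}T^{-j}Y_{l-1}\Big).
\]
By induction each $Y_l$ is separated, and $T^{-(r-l)M}Y_l\subset Y_r$. If the orbit of $x$ never reaches $X_0$, then $T^{rM}x$ lies in some $O_l$, so $T^jx\in Y_l\cup Y_{l-1}$ for some $j\geq rM$, and the orbit meets $Y_r$. Take $Y=Y_r\backslash X_0$. The number of steps is bounded by compactness.
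\end{proof}

\begin{proof}[Proof of Theorem~\ref{uniqueness}]
Our unitary will satisfy $U\phi(p_v)U^*=p_v$, so it suffices to consider $\Ff=\{s_e:e\in E^1\}$. Choose $M$ with $4\pi/M<\eta/2$. Apply Proposition~\ref{aperiodic} with $\eta/4$ in place of $\eta$ and with $\eta'=\eta/(4M+4)$. Write $T=T_g$ and $t_e=gs_e$, and take $Y$ from Lemma~\ref{marker}.

Choose a partition $\Gamma_0$ of $Y\cup X_0$ into cylinder sets, which we identify with a set of paths. We take it so fine that, for $\gamma\in\Gamma_0$ and $|\nu|$ at most one more than the bound in Lemma~\ref{marker}, each nonzero $t_\nu s_\gamma$ has the form $s_{\gamma'}$ with $Z(\gamma')$ either contained in $Y$ or disjoint from it. We write $t_es_\gamma=s_{e\ast\gamma}$, and let $\Gamma_{j+1}$ consist of the paths $e\ast\gamma$ with $\gamma\in\Gamma_j$ whose cylinders are disjoint from $Y$. Then $\Gamma_j$ partitions the set of points which first reach $Y\cup X_0$ after $j$ steps. So
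\[
\Gamma:=\bigcup_j\Gamma_j\quad\text{and}\quad\Gamma':=X_0\cup\{e\ast\gamma:\gamma\in\Gamma,\ s(e)=r(\gamma)\}
\]
are finite partitions of $X$, and they have the same members outside $Y$. None of these choices depends on $\phi$. Below, $O(\eps)$ denotes a quantity bounded by $\eps$ times a constant depending only on them, and we suppose that $\eps$ is small.

We first normalise $\phi$. There is a unitary $x$ such that $\Ad x\circ\phi$ is homotopic to $\id$ through homomorphisms which fix the $p_v$. Each $x\phi(p_v)$ is a unitary from $(\phi(p_v),h)$ to $v$, and by Proposition~\ref{matching} there is a table $y_v$ with the same index and width at most $6\eps$. Then $y=\sum_vy_v$ is a unitary with $\|y\cdot h\|\leq6\eps$, and by \eqref{K1inj}, $yx^*$ is connected to $1$ through unitaries commuting with the $p_v$. So $\psi:=\Ad y\circ\phi$ is homotopic to $\id$ through homomorphisms which fix the $p_v$. It takes tables to tables, and $\|\delta\psi(s_e)-iF(e)\psi(s_e)\|\leq13\eps$.

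Next we move the difference between $\psi$ and $\id$ into $Y$. The tables
\[
U_\Gamma=\sum_{\gamma\in\Gamma}s_\gamma\psi(s_\gamma)^*\quad\text{and}\quad U_{\Gamma'}=\sum_{\gamma\in\Gamma'}s_\gamma\psi(s_\gamma)^*
\]
are unitaries of width $O(\eps)$ which commute with the $p_v$. Since $t_e=\sum_{\gamma}s_{e\ast\gamma}s_\gamma^*$, we have $U_{\Gamma'}\psi(t_e)U_\Gamma^*=t_e$. Thus
\[
U_\Gamma\psi(t_e)U_\Gamma^*=ut_e\quad\text{for }u:=U_\Gamma U_{\Gamma'}^*,
\]
and $u$ is the identity outside $Y$. The same formulas applied to the homotopy from $\id$ to $\psi$ connect $1$ to $u$ through unitaries which commute with the $p_v$ and are the identity outside $Y$. So the part of $u$ on each $Y\cap Z(v)$ has index $0$. Now Lemma~\ref{homotopy} gives a path $(u_t)$ of such unitaries in $L(E)$, from $u_0=1$ to $u_1=u$, which has Lipschitz constant $4\pi$ and satisfies $\|\delta(u_t)\|=O(\eps)$.

Finally we spread $u$ along the tower over $Y$. Put $\lambda(a)=\sum_et_eat_e^*$ and
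\[
U_1=1+\sum_{j=0}^{M-1}\lambda^j(u_{1-j/M}-1).
\]
The $j$-th term is supported on $T^{-j}Y$, so $U_1$ is a unitary which commutes with the $p_v$, and $t_eU_1=(1+\lambda(U_1-1))t_e$. The unitary $U_1^*u(1+\lambda(U_1-1))$ is a copy of $u_{1-j/M}^*u_{1-(j-1)/M}$ on $T^{-j}Y$ for $1\leq j\leq M$, and is $1$ elsewhere, including on $Y$. Hence
\[
\|U_1^*U_\Gamma\psi(t_e)U_\Gamma^*U_1-t_e\|\leq4\pi/M.
\]
Since $\|\delta\lambda(a)\|\leq\|\delta(a)\|+2\|\delta(g)\|\,\|a\|$, induction on $j$ shows that the unitary $\lambda^j(u_t)$ in the corner over $T^{-j}X$ has derivative of norm at most $2j\eta'+O(\eps)$. Cutting down to the disjoint sets $T^{-j}Y$ gives $\|\delta(U_1)\|\leq2M\eta'+O(\eps)$.

We take $U=WU_1^*U_\Gamma\psi(W)^*y$. Using $\|W^*s_eW-t_e\|\leq\eta/4$ twice, we get $\|U\phi(s_e)U^*-s_e\|\leq\eta/2+4\pi/M<\eta$. Since $\|\delta\psi(W)\|\leq\eta'+O(\eps)$, we also have
\[
\|U\cdot h\|\leq\|y\cdot h\|+\|\delta(Uy^*)\|\leq(2M+2)\eta'+O(\eps)=\eta/2+O(\eps),
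\]
and this is less than $\eta$ when $\eps$ is small enough.
\end{proof}

\section{The intertwining argument}\label{sec:intertwine}

We use Elliott's approximate intertwining, keeping track of the perturbations as well as the homomorphisms. A general framework of this kind is developed in \cite{Sz2}, but our maps are only approximately equivariant, so we give the details.

\begin{proof}[Proof of sufficiency in Theorem~\ref{main}]
Put $B_n=C^*(E)$ and $\theta_n=\theta$ for even $n\geq0$, and $B_n=C^*(E')$ and $\theta_n=\theta^{-1}$ for odd $n$. We construct finite sets $\Ff_n\subset B_n$, numbers $\eps_n\leq2^{-n}$, $\eps_n$-maps $(\phi_n,h_n)$ from $B_n$ to $B_{n+1}$ with $\phi_n\simeq\theta_n$, and unitaries $U_n\in B_{n+1}$ in the dense $*$-subalgebra. Writing $\phi_n'=\Ad U_n\circ\phi_n$ and $h_n'=U_n\cdot h_n$, we require that
\begin{enumerate}
\item[(i)] $\Ff_0$ contains the generators of $B_0$, and $\Ff_{n+1}$ contains the generators of $B_{n+1}$, the set $\phi_n'(\Ff_n)$ and the element $h_n'$;
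\item[(ii)] Theorem~\ref{uniqueness} for $\Ff_n$ and $\eta=2^{-n-1}$ applies to $2\eps_n$-maps;
\item[(iii)] $\|\phi'_{n+1}(\phi_n'(a))-a\|<2^{-n}$ for $a\in\Ff_n$, and $\|h'_{n+1}+\phi'_{n+1}(h_n')\|<2^{-n}$.
\end{enumerate}

We start with Proposition~\ref{existence} and $U_0=1$. Suppose that we have reached stage $n$, and choose $\Ff_{n+1}$ as in (i). By Proposition~\ref{existence}, Lemma~\ref{compose} and \eqref{leibniz}, we can choose $\eps_{n+1}$ satisfying (ii) and an $\eps_{n+1}$-map $(\phi_{n+1},h_{n+1})$ with $\phi_{n+1}\simeq\theta_{n+1}$, such that
\[
(\phi_{n+1}\circ\phi_n,\hat h),\quad\text{where }\hat h:=h_{n+1}+\phi_{n+1}(h_n),
\]
is a $2\eps_n$-map, and such that $y:=\phi_{n+1}(U_n)$ satisfies
\begin{equation}\label{ygood}
\|\delta_{h_{n+1}}(y^*)-\phi_{n+1}(\delta(U_n^*))\|<2^{-n-1}.
\end{equation}
Since $\phi_{n+1}\circ\phi_n\simeq\id$, Theorem~\ref{uniqueness} gives a unitary $U$ such that $\Ad U\circ\phi_{n+1}\circ\phi_n$ is within $2^{-n-1}$ of the identity on $\Ff_n$ and $\|U\cdot\hat h\|<2^{-n-1}$. Put $U_{n+1}=Uy^*$. Then $\phi'_{n+1}\circ\phi_n'=\Ad U\circ\phi_{n+1}\circ\phi_n$, which gives the first half of (iii). For the second, we compare
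\begin{align*}
y\cdot\hat h&=h_{n+1}+y\phi_{n+1}(h_n)y^*-iy\,\delta_{h_{n+1}}(y^*),\\
h_{n+1}+\phi_{n+1}(h_n')&=h_{n+1}+y\phi_{n+1}(h_n)y^*-iy\,\phi_{n+1}(\delta(U_n^*)).
\end{align*}
By \eqref{ygood} these differ by less than $2^{-n-1}$. The isometric action of $U_{n+1}$ takes the first to $U\cdot\hat h$ and the second to $h'_{n+1}+\phi'_{n+1}(h'_n)$. This completes the construction.

From (i) and (iii) we get $\|\phi'_{n+2}(a)-\phi_n'(a)\|<2^{1-n}$ for each generator $a$ of $B_n$. We also get
\begin{align*}
\|h'_{n+2}-h_n'\|&\leq\|h'_{n+2}+\phi'_{n+2}(h'_{n+1})\|+\|h'_{n+1}+\phi'_{n+1}(h'_n)\|\\
&\qquad+\|\phi'_{n+2}(\phi'_{n+1}(h_n'))-h_n'\|<2^{1-n}.
\end{align*}
So $\phi'_{2n}$ and $\phi'_{2n+1}$ converge pointwise to homomorphisms $\Phi$ and $\Psi$, which are mutually inverse by (iii), and $h'_{2n}$ converges to a self-adjoint element $h$. We have
\[
\delta_{h'_{2n}}\phi'_{2n}(p_v)=0\quad\text{and}\quad\|\delta_{h'_{2n}}\phi'_{2n}(s_e)-iF(e)\phi'_{2n}(s_e)\|\leq\eps_{2n}.
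\]
Since $\delta$ is closed, it follows that $\Phi(p_v)$ and $\Phi(s_e)$ are in its domain, with $\delta_h\Phi(p_v)=0$ and $\delta_h\Phi(s_e)=iF(e)\Phi(s_e)$. Thus $\Phi$ carries $\alpha$ to the dynamics generated by $\delta_h$, which is a cocycle perturbation of $\alpha'$.

For large $n$, a unitary near $1$ conjugates each $\phi'_{2n}(p_v)$ to $\Phi(p_v)$, and then the unitaries \eqref{uv} are near the identity. So $\Phi\simeq\phi'_{2n}\simeq\theta$.
\end{proof}

\section{Examples}

\begin{ex}
Suppose that $E$ is strongly connected. Then there is only one number $\beta_C$, and $\Dd(\tilde E,F)$ is a tree. So two non-lattice potentials on $E$ give cocycle conjugate dynamics on $C^*(E)$, and also on $\T C^*(E)$, if and only if they have the same critical inverse temperature. For one vertex and two loops, the non-lattice condition says that $F(e_1)/F(e_2)$ is irrational. We find that these quasi-free flows on $\Oo_2$ are classified by the solution $\beta$ of $e^{-\beta F(e_1)}+e^{-\beta F(e_2)}=1$.
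\end{ex}

\begin{ex}
Let $E$ be the graph of \cite[Example~6.1]{aHLRS}, which has two loops at $v$, three loops at $w$, and an edge from $v$ to $w$. The ordered set $\Pp(\tilde E)$ has no nontrivial automorphisms, and $\Dd(\tilde E,F)$ has no cycles. So the non-lattice dynamics on either $C^*(E)$ or $\T C^*(E)$ given by potentials on $E$ are classified by the pair $(\beta_{\{v\}},\beta_{\{w\}})\in(0,\infty)^2$. When $\beta_{\{v\}}<\beta_{\{w\}}$, there are no KMS states at $\beta_{\{v\}}$. Thus the invariant involves the KMS states of subquotients as well as those of the algebra.
\end{ex}

\begin{ex}\label{holonomy}
Let $E$ have vertices $u_1,u_2,w_1,w_2$, two loops at each vertex, and an edge $e_{jk}$ from $w_k$ to $u_j$ for $j,k\in\{1,2\}$. Fix weights on the loops which are non-lattice and give four distinct numbers $\beta_{\{u_j\}}$, $\beta_{\{w_k\}}$, and let the weights $F(e_{jk})$ vary. These do not affect the dimensions of the KMS simplices \cite{CT}, and by Corollary~\ref{nosources} all the resulting dynamics on $C^*(E)$ are cocycle conjugate.

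Now consider $\T C^*(E)$. An isomorphism satisfying (a) fixes every component, and hence acts trivially on $\Pp(\tilde E)$. The dominant pairs are $(\{u_j\},u_j)$, $(\{w_k\},w_k)$, and those $(\{u_j\},w_k)$ with $\beta_{\{w_k\}}<\beta_{\{u_j\}}$. If one of these four inequalities fails, then $\Dd(\tilde E,F)$ has no cycles, and the dynamics on $\T C^*(E)$ are all cocycle conjugate too. If they all hold, then there is one cycle, and
\[
\kappa(\{u_j\},w_k)=c_{jk}\exp\big({-\beta_{\{u_j\}}}F(e_{jk})\big)
\]
for constants $c_{jk}$ which depend only on the loops. So two of these dynamics are cocycle conjugate if and only if they have the same value of
\[
F(e_{11})-F(e_{12})-F(e_{21})+F(e_{22}).
\]
\end{ex}

\section{Concluding Remarks}

\subsection{The range of the invariant}
Multiplying $F$ by a constant on the edges of $C$ divides $\beta_C$ by that constant. So the $\beta_C$ can be arbitrary positive numbers, in contrast with the number-theoretic restrictions for $F=1$ found in \cite[\S7.1]{aHLRS}. When they are distinct, the amplitude class is arbitrary too.

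\begin{prop}\label{range}
Suppose that $F$ is a non-lattice potential on $E$ for which the $\beta_C$ are distinct, and that $c\in H^1(\Dd(E,F);\RR)$. Then there are a finite graph $E'$, a non-lattice potential $F'$, and an isomorphism of $C^*(E)$ onto $C^*(E')$ which satisfies \textnormal{(a)} and carries $c$ to the amplitude class of $(E',F')$.
\end{prop}

\begin{proof}
Suppose that $r(e)\in C$, $s(e)\notin C$, and $s(e)$ is not a source. Replace $e$ by new edges $[ef]$ from $s(f)$ to $r(e)$, one for each $f\in s(e)E^1$. Then $s_e\mapsto\sum_fs_{[ef]}s_f^*$ defines an isomorphism of the graph algebras which fixes the other generators, with inverse $s_{[ef]}\mapsto s_es_f$. The nontrivial components are unchanged. By repeating this move along suitable paths, we reach a graph $E'$ which has an edge $e_{C,z}\in CE'^1z$ for every dominant pair $(C,z)$. We keep the old weights inside the components, and fix any weights on the remaining edges other than the $e_{C,z}$.

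For the moment we allow the numbers $F'(e_{C,z})$ to be any reals. Since the $\beta_C$ are distinct, $k(C,z)=1$, and
\[
\kappa(C,z)=\kappa_0(C,z)+\kappa_1(C,z)e^{-\beta_CF'(e_{C,z})},
\]
where $\kappa_1(C,z)>0$ is fixed and $\kappa_0(C,z)$ depends only on the $F'(e_{D,z})$ with $D>C$. Represent $c$ by a cochain, and work downwards through the components. For each $C$, choose $a_C$ so large that $e^{a_C+\beta_Cc(C,z)}>\kappa_0(C,z)$ for all relevant $z$, and solve $\kappa(C,z)=e^{a_C+\beta_Cc(C,z)}$ for $F'(e_{C,z})$. Finally, add $G(s(e))-G(r(e))$ to $F'(e)$, where $G$ is constant on strongly connected components and increases rapidly along the order. This makes $F'$ positive, and changes the amplitude cochain by a coboundary.
\end{proof}

\subsection{Lattice potentials}
Theorem~\ref{main} does not cover lattice potentials such as $F=1$, nor potentials of mixed sign, and it is false without the non-lattice hypothesis. For example, the gauge dynamics on $\Oo_2$ has inverse temperature $\ln2$, and so do many non-lattice dynamics, but $\alpha_{2\pi}$ is the identity for the first and is outer for the others. The hypothesis enters our proof only through Condition (K) and the asymptotics in Lemma~\ref{renewal}. For a lattice component, the counting functions oscillate, and the single number $m_C(P)$ would have to be replaced by finer data, such as the dimension groups used in \cite{BK}.

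\end{document}
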